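# Uniform sparse recovery from $O(s\log n+s\log s\log\log s)$ random Fourier measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudelson and Vershynin conjectured that $O(s\log n)$ random rows of the $n\times n$ discrete Fourier matrix suffice to recover every $s$-sparse vector by $\ell_1$ minimization. We prove this for $s\le n^{1/\log\log n}$, where it is optimal among all measurement matrices. For larger $s$ we prove it up to a factor $\log\log s$. The best previous bound, $O(s\log s\log(en/s))$, is sharp for Walsh–Hadamard matrices. We get past it using additive combinatorics.

## 1. Introduction

Let $G=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_\rho}$ have order $n\ge2$. For $x\in\mathbb C^G$ put
$$\hat x(t)=\sum_{\xi\in G}x(\xi)\chi(t,\xi),\qquad \chi(t,\xi)=\exp\Big(2\pi i\sum_a t_a\xi_a/n_a\Big).$$
The ordinary DFT is the case $\rho=1$, and imaging uses $\rho=2,3$. Let $t_1,\dots,t_m$ be independent and uniform in $G$, and let $\Phi x=m^{-1/2}(\hat x(t_i))_{i\le m}$.

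Berk et al. [1] ask whether Fourier measurements can be as efficient as Gaussian ones for generative priors. Up to constant factors, this has been open even for the most basic prior, sparsity. Gaussian matrices recover all $s$-sparse vectors from $O(s\log(en/s))$ measurements, and no matrix does better [10, Chapters 9–10]. One fixed sparse vector is recovered from $O(s\log n)$ Fourier measurements [6]. Rudelson and Vershynin [14] conjectured the same count for all sparse vectors at once. The known sufficient counts are as follows.

| Source | Order of $m$ |
|---|---|
| Candès–Tao [7] | $s\log^6n$ |
| Rudelson–Vershynin [14] | $s\log^2s\,\log n\,\log(s\log n)$ |
| Cheraghchi–Guruswami–Velingker [8] | $s\log^3s\,\log n$ |
| Bourgain [3] | $s\log s\,\log^2n$ |
| Haviv–Regev [12] | $s\log^2s\,\log n$ |
| Burstein–Iosevich–Krause [5] (2026) | $s\log s\,\log(en/s)$ |

These bounds hold for all unitary matrices with entries of equal modulus. Błasiok et al. [2] showed that the last is necessary for $G=\mathbb Z_2^{\log_2n}$ over a wide range of $s$. So no argument of that generality can prove the conjecture.

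**Theorem 1.** There is an absolute constant $C$ with the following property. Let $s\ge3$, $0<\delta\le1/2$ and
$$m\ge\delta^{-C}s\,(\rho\log n+\log s\log\log s).$$
Then, with probability at least $1-\exp(-\delta^2m/(Cs))$,
$$\|\Phi x\|_2^2\ge(1-\delta)\|x\|_2^2\qquad\text{for all $x$ with }\|x\|_1\le\sqrt s\,\|x\|_2 .$$

**Corollary 2.** Let $s\ge3$ and $m\ge Cs(\rho\log n+\log s\log\log s)$. With probability at least $1-e^{-m/(Cs)}$, the following holds for all $x,y,\eta$ with $\|\Phi x-y\|_2\le\eta$. Every minimizer $x^\sharp$ of $\|z\|_1$ subject to $\|\Phi z-y\|_2\le\eta$ satisfies
$$\|x^\sharp-x\|_2\le \sigma_s(x)/\sqrt s+6\eta,$$
where $\sigma_s(x)$ is the $\ell_1$ distance from $x$ to the $s$-sparse vectors.

For fixed $\rho$ and $s\le n^{1/\log\log n}$, the count is $O(s\log(n/s))$, which is the Gaussian rate. It improves on [5] by an unbounded factor whenever $s\to\infty$ and $\log(n/s)/\log\log s\to\infty$.

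We prove only the lower half of the restricted isometry property, which is the half that recovery needs. The upper half at this sample size remains open, as does the removal of $\log\log s$ for the largest $s$. Theorem 1 applies to any prior whose difference set lies in the cone above, but we do not settle the question of [1] for arbitrary networks.

**Plan.** Normalize $\|x\|_1\le1$. Generic arguments describe the level set $\{|\hat x|\approx1/K\}$ with $K^2\log n\log s$ bits, and we need about $K^2\log n$. Section 3 puts the frequencies responsible for this level into a cheaply described *container* of size $K^{O(1)}s$. Section 4 reduces the size to $s(\log s)^{O(1)}$. Section 5 combines all levels, and Section 6 is the sampling argument. The group matters only through its number of subgroups, much as in Green's work on random Cayley graphs [11].

## 2. Preliminaries

All implied constants are absolute. We write $\mathbb E_t,\mathbb P_t$ for averages over uniform $t\in G$, and $\mu_X$ for the uniform probability measure on $X$. The letter $\omega$ denotes an element of $\{\pm1,\pm i\}$. Every $z\in\mathbb C$ has $\operatorname{Re}\omega z\ge|z|/\sqrt2$ for some $\omega$.

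The additive energy $E(X)=\mathbb E_t|\hat1_X|^4$ counts the solutions of $a+b=c+d$ in $X$. More generally, $\mathbb E_t|\hat 1_X|^k$ is monotone in $X$ for even $k$.

**Cost.** Fix $\delta$ and put $L=\rho\log(2n/\delta)$. Consider finite objects, such as subsets of $G$ or functions on $G$ with algebraic values. The *cost* $\ell(a\mid b)$ is the prefix Kolmogorov complexity of $a$ given $b$ and $n_1,\dots,n_\rho$.

This is only bookkeeping for union bounds. We use Kraft's inequality $\sum_a2^{-\ell(a)}\le1$, and the fact that costs add along an explicit construction, with $O(1)$ overhead per step. An element of a known set $\Omega$ costs $O(\log2|\Omega|)$. A subgroup has $\rho$ generators, so it costs $O(L)$. Numerical parameters are always assumed to cost $O(L)$. In every application they are explicit expressions in boundedly many integers of size $(2n/\delta)^{O(1)}$.

**Cited results.** We use the following two theorems.

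**Theorem A** (Reiher–Schoen [13]). If $E(A)\ge|A|^3/K$, then some $A'\subset A$ has $|A'|\ge|A|/(2\sqrt K)$ and $|A'-A'|\lesssim K^4|A'|$.

**Theorem B** (Sanders [15]). If $|A-A|\le K|A|$ with $K\ge3$, then $2A-2A$ contains a proper coset progression of dimension $O(\log^6K)$ and size at least $e^{-O(\log^7K)}|A|$.

A coset progression is the sum of a subgroup and a generalized arithmetic progression. A translate of the one in Theorem B therefore costs $O(L\log^6K)$. We also use the Plünnecke–Ruzsa inequality: $|A-A|\le K|A|$ implies $|aA-bA|\le K^{a+b}|A|$.

**Elementary facts.** For a fixed $\omega$, define the symmetric *bias*
$$[X,Y]=\mathbb E_{\xi\in X,\,t\in Y}\operatorname{Re}\omega\chi(t,\xi).$$
Thus $[\xi,Y]=\operatorname{Re}\omega\hat\mu_Y(\xi)$. Call $(X,Y)$ a *$(K,M)$-rectangle* if $[X,Y]\ge1/K$ and $|X||Y|\ge nK^2/M$.

**(F1)** By Parseval, $\#\{|\hat x|\ge\theta\}\le n\|x\|_2^2/\theta^2$.

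**(F2)** A $(K,M)$-rectangle has $|X||Y|\le nK^2$, and at least $|Y|/(4M)$ points $t\in Y$ satisfy $[X,t]\ge1/(2K)$. Indeed, on $Y$ the function $[X,t]$ has mean at least $1/K$ and mean square at most $n/(|X||Y|)$. Both claims follow by Cauchy–Schwarz.

**(F3)** If $|X|\le\sigma$ and $\sum_{\xi\in X}[\xi,Y]\ge\theta\sigma$, then for some $T\in\{1,2,4,\dots\}$,
$$\#\{\xi\in X:[\xi,Y]\ge T\theta/2\}\ge\sigma T^{-3/2}/4 .$$
Otherwise the sum would be at most $\frac{\theta\sigma}2(1+\frac14\sum_TT^{-1/2})<\theta\sigma$. Necessarily $T\theta\le2$.

**(F4)** (Maurey's method.) If $\tilde\nu$ is the empirical measure of $u$ independent samples from a probability measure $\nu$, then $\mathbb P(|\hat{\tilde\nu}(t)-\hat\nu(t)|\ge\theta)\le4e^{-u\theta^2/4}$ for each $t$.

The next lemma is multiplicative weights with one entropy budget shared by all scales. This sharing is the main idea of [5]. Our version lets the target grow.

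**Lemma 3.** Let $y_j,\pi_j$ ($0\le j\le J$) be nonnegative vectors on a finite set, with $\sum\|y_j\|_1\le1$, $\sum\|\pi_j\|_1\le1$ and $y_j\le R\pi_j$, where $R\ge1$. Let $\theta_j\in(0,1]$, and let $\mathcal F_j=-\mathcal F_j$ be families of $[-1,1]$-valued *tests*. Put $p_{-1}=0$. One can form $p_j$ by multiplying $p_{j-1}+\pi_j$ by $T_j$ factors $1+\theta_j\phi/2$ with $\phi\in\mathcal F_j$, so that
$$|\langle\phi,y_0+\dots+y_j-p_j\rangle|\le\theta_j\quad(\phi\in\mathcal F_j),\qquad\sum_j\theta_j^2T_j\le4\log(eR).$$

*Proof.* The function $\mathcal D(y,p)=\sum(y\log(y/p)-y+p)$ is nonnegative and subadditive in the pair $(y,p)$. Adding the pairs $(y_j,\pi_j)$ therefore raises it by at most $\log R+1$ in total.

Let $y$ be the current target. While some test has $\langle\phi,y-p\rangle>\theta_j$, multiply $p$ by $1+\theta_j\phi/2$. Since $\log(1+z)\ge z-z^2$ for $|z|\le1/2$, each such step lowers $\mathcal D$ by at least $\theta_j^2/4$. ∎

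**Lemma 4.** Let $Y\subset\Gamma$ with $|\Gamma|\le R|Y|$, let $\Omega\subset G$, and let $0<\theta\le1$. Some $\Gamma'\supset\{\xi\in\Omega:[\xi,Y]\ge\theta\}$ satisfies
$$|\Gamma'|\le\frac{4n}{\theta^2|Y|},\qquad\ell(\Gamma'\mid\Gamma,\Omega)\lesssim L+\theta^{-2}\log(eR)\log(2|\Omega|).$$

*Proof.* Apply Lemma 3 with $y_0=\mu_Y$, $\pi_0=\mu_\Gamma$, accuracy $\theta/4$, and tests $\pm\operatorname{Re}\omega\chi(\cdot,\xi)$ for $\xi\in\Omega$. Take $\Gamma'=\{\xi\in\Omega:\operatorname{Re}\omega\hat p_0(\xi)\ge3\theta/4\}$ and use (F1). ∎

The next lemma loses logarithms of the error parameter, but no additional $\log n$.

**Lemma 5.** Let $\nu$ be a probability measure with $\|\nu\|_\infty\le1/r$. Let $0<\theta\le1$ and $N\ge3/\theta$. Some set $\Gamma$ contains all but $n/(rN)$ points of $\{|\hat\nu|\ge\theta\}$ and satisfies
$$|\Gamma|\le5n/(r\theta^2),\qquad\ell(\Gamma)\lesssim\theta^{-2}L\log^7N .$$

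*Proof.* For each $\omega$ we cover $\{\operatorname{Re}\omega\hat\nu\ge\theta/2\}$ greedily. Let $A$ be the uncovered part, and suppose $|A|>n/(8rN)$.

The set $Y=\{t:[A,t]\ge\theta/4\}$ has $\nu(Y)\ge\theta/4$, so $|Y|\ge\theta r/4$. Since $[A,Y]\ge\theta/4$,
$$E(Y)\ge|Y|^4(\theta/4)^4|A|/n\ge N^{-O(1)}|Y|^3 .$$
Theorems A and B give $Y_1\subset Y$ and a coset progression $P\subset2Y_1-2Y_1$ with $|P|\ge e^{-O(\log^7N)}r$ and $|Y_1-P|\le N^{O(1)}|Y_1|$. By averaging, some set $Y'=Y_1\cap(z+P)$ has $|Y'|\ge N^{-O(1)}|P|$.

We have $[A,Y']\ge\theta/4$. By (F3) and Lemma 4 with $\Omega=G$, for some $T\le8/\theta$ we cover a fraction $T^{-3/2}/4$ of $A$. The covering set has size $O(n/(T^2\theta^2|Y'|))$. It costs $O((T\theta)^{-2}L\log^6N)$, including the cost of $z+P$.

Initially $|A|\le4n/(r\theta^2)$, so $\sum T^{-3/2}\lesssim\log N$ over all steps. The union $\Gamma_0$ of the covering sets therefore has the required cost and has size at most $e^{O(\log^7N)}n/r$. It misses at most $n/(2rN)$ points of $\{|\hat\nu|\ge\theta\}$.

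By (F4), some empirical measure $\tilde\nu$ with $O(\theta^{-2}\log^7N)$ samples has $|\hat{\tilde\nu}-\hat\nu|<\theta/4$ at all but $n/(2rN)$ points of $\Gamma_0$. Take $\Gamma=\Gamma_0\cap\{|\hat{\tilde\nu}|\ge3\theta/4\}$ and use (F1). ∎

For a set $Y$, the measure $\nu=|\hat1_Y|^2/(n|Y|)$ has $\hat\nu(\eta)=|Y\cap(Y+\eta)|/|Y|$ and admits $r=n/|Y|$. So Lemma 5 covers all but $|Y|/N$ points of
$$\operatorname{Sym}_\theta(Y)=\{\eta:|Y\cap(Y+\eta)|\ge\theta|Y|\}$$
by a set of size at most $5|Y|/\theta^2$.

## 3. Containers with polynomial loss

**Proposition 6.** There is an absolute integer $C_0\ge2$ such that, if $|\Lambda|\le s$ and $K\ge C_0$, then some $\Omega\subset G$ satisfies
$$|\Omega|\le K^{C_0}s,\qquad\ell(\Omega)\lesssim\big(K^{15/8}+K^2|\Lambda\cap\Omega|/s\big)L,$$
$$E(\Lambda')\lesssim K^{-2}s|\Lambda'|^2+K^{-9/4}s^3\qquad\text{for all }\Lambda'\subset\Lambda\setminus\Omega .$$
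If $K^2\ge s$, one may take $\Omega=\Lambda$.

*Proof.* Assume $K^2<s$, and put $\gamma=K^{-9/4}$, $\theta=K^{-3/4}$, $u=K^{7/4}$.

To *peel $D$ at level $\lambda$* from a set means the following. While some translate of $D$ contains more than $\lambda$ of its elements, delete those elements and add the translate to $\Omega$.

*Step 1: popular differences.* Let $\Lambda^\pm=\Lambda\cup(-\Lambda)$. Call $\eta$ *popular* if $|\Lambda^\pm\cap(\Lambda^\pm+\eta)|\ge\theta s$. Lemma 5 gives a set of size $K^{O(1)}s$ and cost $O(K^{3/2}L\log^7K)$ containing all but $\gamma s$ popular elements. Peel it from $\Lambda$ at level $s/K^2$. This uses at most $K^2|\Lambda\cap\Omega|/s$ translates. Let $W$ be what remains.

Call a solution of $a+b=c+d$ *generic* if none of $a+b$, $c-a$, $d-a$ is popular. Every $\Lambda'\subset W$ contains at most
$$3K^{-2}s|\Lambda'|^2+3\gamma s^3\tag{1}$$
non-generic solutions.

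*Step 2: seeds.* Apply Theorem A repeatedly to write $W=V_0\sqcup W'$ with $E(W')\le\gamma s^3$. Here $V_0$ is a disjoint union of pieces $A$ with $|A|\ge\sqrt\gamma s/2$, so there are at most $2K^{9/8}$ pieces. Each satisfies $|A\pm A|,|2A-A|\le J|A|$ with $J=K^{O(1)}$.

Fix a piece $A$. We use the Katz–Koester iteration, as in Schoen [16]. For $X\subset A$, call $\eta$ *good* if $X_\eta=X\cap(X+\eta)$ has size at least $|X|^2/(2J|A|)$. Since $\sum_\eta|X_\eta|=|X|^2$, there are at least $|X|/2$ good elements.

Start from $X=A$. Replace $X$ by $X_\eta$ whenever $\eta$ is good and $|X_\eta+A|\le K^{-1/4}|X+A|$. Since $|A|\le|X+A|\le J|A|$, this stops after $O(1)$ steps, with $|X|\ge K^{-O(1)}s$.

Now $X_\eta+A\subset(X+A)\cap(X+A+\eta)$, so every good $\eta$ lies in $\operatorname{Sym}_{K^{-1/4}}(X+A)$. Lemma 5 gives a set of size $K^{O(1)}s$ and cost $O(K^{1/2}L\log^7K)$ containing at least $|X|/4$ elements of $A-A$.

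Let $D_0$ be the union of these sets over all pieces, and let $\Lambda^+=\bigcup_A(2A-A)$. Both have size at most $K^{O(1)}s$, and $\ell(D_0)\lesssim K^{13/8}L\log^7K$. Every $a\in V_0$ satisfies $|(a+D_0)\cap\Lambda^+|\ge K^{-O(1)}s$.

*Step 3: growth.* Suppose that each $a\in V$ has a set $C(a)\subset(a+D)\cap\Lambda^+$ of size $h$. Initially $V=V_0$ and $D=D_0$. Peel $-D$ from $V$ at level $s/u$, using at most $u$ translates. Afterwards each $z$ lies in $C(d)$ for at most $s/u$ elements $d\in V$.

Let $\mathcal Q_a$ be the set of $(b,c,d)\in V^3$ for which $(a,b,c,d)$ is a generic solution. By genericity, a given value of $b$, of $c$ or of $d$ occurs in at most $\theta s$ of these triples. Call $a$ *rich* if $|\mathcal Q_a|\ge\gamma s^2$.

Choose $U,U'\subset V$ by including elements independently with probability $u/s$. For rich $a$, let $N_a$ count the triples of $\mathcal Q_a$ with $b\in U$ and $c\in U'$. Let $w(z)$ count those that also have $z\in C(d)$. Then $\sum_zw(z)=hN_a$, and $w$ is supported in $(a+U-U'+D)\cap\Lambda^+$. Moreover
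$$\mathbb EN_a\ge\gamma u^2,\qquad\operatorname{Var}N_a\le(1+2\theta u)\,\mathbb EN_a\le3K^{-1/4}(\mathbb EN_a)^2 .$$
For fixed $z$, at most $\theta s^2/u$ triples have $z\in C(d)$, and a given $b$ or $c$ occurs in at most $s/u$ of them. Hence
$$\mathbb Ew(z)^2\le(3+\theta u)\,\mathbb Ew(z)\le2\theta u\,\mathbb Ew(z).$$
So with probability at least $1/2$ we have $|U|,|U'|\le2u$, $N_a\ge\mathbb EN_a/2$ and $\sum_zw(z)^2\le16\theta uh\,\mathbb EN_a$. In that event Cauchy–Schwarz gives
$$|\operatorname{supp}w|\ge\frac{h\gamma u}{64\theta}=\frac{hK^{1/4}}{64}\ge hK^{1/8}.$$

Run $O(\log K)$ independent trials. Replace $D$ by the union of the sets $U-U'+D$ over the trials with $|U|,|U'|\le2u$. For some outcome, all but $\gamma s$ rich elements now satisfy the hypothesis with $\lceil hK^{1/8}\rceil$ in place of $h$. Discard the exceptions and the non-rich elements from $V$. By symmetry, an element $a$ lies in at most $4|\mathcal Q_a|\le4s^2$ generic solutions. So the discarding destroys at most $8\gamma s^3$ of them.

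A round costs $O(uL\log K)$ and multiplies $|D|$ by at most $K^{O(1)}$. After $O(1)$ rounds $h>|\Lambda^+|$, so $V$ is empty. Thus $V_0\setminus\Omega$ contains $O(\gamma s^3)$ generic solutions. Combine this with (1) and the inequality $E(\Lambda')^{1/4}\le E(\Lambda'\cap V_0)^{1/4}+E(W')^{1/4}$. ∎

## 4. Containers with polylogarithmic loss

Fix the absolute constants $k=40C_0$ and $q=17k$. Throughout this section $K$ exceeds a sufficiently large absolute constant.

**Lemma 7.** Let $|X|=\sigma$ and $1\le R\le K^{k/8}$. Some $\Gamma$ satisfies
$$|\Gamma|\lesssim R\sigma,\qquad\ell(\Gamma)\lesssim KL,\qquad\mathbb E_t|\hat1_{X\setminus\Gamma}/\sigma|^k\le\frac1{R\sigma}.$$

*Proof.* We cover greedily. Let $X'$ be the uncovered part, put $f=\hat1_{X'}/\sigma$, and suppose $\mathbb E_t|f|^k>1/(R\sigma)$.

By Parseval, the points with $|f|\le K^{-1/4}$ contribute at most $K^{-(k-2)/4}/\sigma\le1/(2R\sigma)$. So there are $\omega$ and a dyadic $\theta\in[K^{-1/4}/4,1]$ for which $Y=\{\operatorname{Re}\omega f\ge\theta\}$ satisfies $\theta^4|Y|/n\gtrsim1/(R\sigma)$.

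Since $\sum_{\xi\in X'}[\xi,Y]\ge\theta\sigma$, at least $\theta\sigma/2$ points of $X'$ have $|\hat\mu_Y|\ge\theta/2$. Lemma 5 with $N=K^k$ covers at least $\theta\sigma/4$ of them. The covering set has size $O(\theta^2R\sigma)$ and cost $O(K^{1/2}L\log^7K)$.

Over all steps $\sum\theta\le4$. Hence there are $O(K^{1/4})$ steps, and the total size is $O(R\sigma)$. ∎

The next lemma is the key step. It passes from a possibly large container for one side of a rectangle to a small container for part of the other side. It does so at a cost below $K^2L$. We apply a nonlinearity to a noisy estimate of $\hat\mu_X$ and then threshold the Fourier coefficients, in the spirit of message passing [9].

**Lemma 8.** Let $(\log K)^{30}\le M\le K^{1/q}$. Let $(X,Y)$ be a $(K,M)$-rectangle, with $Y\subset\Gamma$ and $|\Gamma|\le R|Y|$. Assume one of the following:

- (a) $R\le M$;
- (b) $R\le K^{k/4}$ and $\mathbb E_t|\hat\mu_X|^k\le M^{-q}/(R|X|)$.

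Then some $\Gamma'$ satisfies
$$|\Gamma'|\le M^q|X|,\qquad|X\cap\Gamma'|\ge M^{-q}|X|,\qquad\ell(\Gamma'\mid\Gamma)\lesssim K^2L/M .$$

*Proof.* Put $\sigma=|X|$, $f=\hat\mu_X$, $d=2k+1$ and $\tau=M^{-3}K^{1-d}/\sigma$. Write $\check y(\xi)=\mathbb E_t\,y(t)\overline{\chi(t,\xi)}$ for the inverse transform.

*Truncation.* Apply Lemma 5 to $\mu_X$ with $\theta=M^2/K$ and $N=K^{2d}$. It gives a set $\Gamma_1$ of cost $O(K^2L/M)$ and size at most $5|Y|/M^3$. Let $v=1_{\Gamma\setminus\Gamma_1}$. By (F2),
$$\alpha:=\mathbb E_tv\le\frac{RK^2}\sigma,\qquad\mathbb E_t\,v|f|^{d+1}\ge(2K)^{-d-1}\frac{|Y|}{8Mn}\ge4\tau .\tag2$$
On the support of $v$ we have $|f|\le M^2/K$, outside a set of density $1/(\sigma N)$. By Parseval,
$$\mathbb E_t\,v|f|^{2j}\le2(M^2/K)^{2j-2}/\sigma\qquad(1\le j\le d).\tag3$$

*The estimator.* Let $\mu_i=\mu_X$ for $i\le k+1$, and $\mu_i=\mu_{-X}$ for $k+1<i\le d$. Let $\tilde\mu_i$ be independent empirical versions of these, each with $u=\lceil K^2/M\rceil$ samples. Define
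$$y=v\prod_{i=1}^d\hat{\tilde\mu}_i,\qquad\Gamma'=\{|\check y|\ge\tau\}.$$
Every outcome has the required cost.

Write $y=y_0+y_1$. In case (a) take $y_1=0$. In case (b) take $y_1=v\prod_i(\hat{\tilde\mu}_i-\hat\mu_i)$.

Expand each factor of $y$ as its mean plus a fluctuation of variance at most $1/u$. The resulting terms are orthogonal. A term with $j$ means has expected squared norm at most $u^{j-d}\,\mathbb E_tv|f|^{2j}$. We use (3) for $j\ge1$. The term $j=0$ belongs to $y_0$ only in case (a), where we use (2). This gives
$$\mathbb E\|\check y_0\|_2^2\le2^{d+1}(M^2/K)^{2d-2}/\sigma\le P\tau^2\sigma,\qquad P:=M^{4d+3}.\tag4$$
The mean of $\check y_0(\xi)$, over the samples and over $\xi\in X$, is $\mathbb E_tv|f|^{d+1}\ge4\tau$. By (4) and Cauchy–Schwarz,
$$\mathbb E\,\#\{\xi\in X:|\check y_0(\xi)|\ge2\tau\}\ge4\sigma/P .$$

We show below that
$$\mathbb E\,\#\{|\check y_1|\ge\tau/2\}\le\sigma/P.\tag5$$
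Given this, $\mathbb E|X\cap\Gamma'|\ge3\sigma/P$ and $\mathbb E|\Gamma'|\le5P\sigma$. So some outcome has $|X\cap\Gamma'|-|\Gamma'|/(5P^2)\ge2\sigma/P$. Since $5P^2\le M^q$, this outcome proves the lemma.

*Proof of (5) in case (b).* Put $\beta=M^{-q}/R\ge K^{-1-k/4}$ and $h=\lceil k\log_2K\rceil$. Then $16h\le M$ and $h/u\le1/K$. The function $\kappa=|\check v|^2/\alpha$ is a probability measure with $\|\kappa\|_\infty\le\alpha$. Let $W=\kappa*\tilde\mu_1*\dots*\tilde\mu_d$. Symmetrization and Khintchine's inequality, applied in each of the $d$ blocks of samples, give
$$\mathbb E|\check y_1(\xi)|^{2h}\le(8h/u)^{dh}\alpha^h\,\mathbb EW(\xi)^h .$$

Now $W(\xi)$ is an average over $u^d$ tuples of sample indices. Expand $W(\xi)^l$ for $l\le h$, and fix the first $l-1$ tuples. Let $I$ be the set of positions at which the last tuple repeats an index already used. A given $I$ occurs for a fraction at most $(h/u)^{|I|}$ of the last tuples. Averaging over the fresh samples bounds the last factor by the supremum of $\kappa$ convolved with the measures $\mu_i$, $i\notin I$. There are two cases.

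- If $|I|\le k+1$, this supremum is at most $\mathbb E_t|f|^k\le\beta/\sigma$.
- If $|I|\ge k+2$, it is at most $\alpha$, and $(h/u)^{|I|}\alpha\le K^{-k}R/\sigma\le\beta/\sigma$.

Thus $\mathbb EW(\xi)^l\le(2^d\beta/\sigma)\,\mathbb EW(\xi)^{l-1}$. Since $\sum_\xi W(\xi)=1$, Markov's inequality bounds the left side of (5) by
$$\frac\sigma\beta\Big(\frac4{\tau^2}\Big(\frac{16h}u\Big)^d\frac{\alpha\beta}\sigma\Big)^h\le\frac\sigma\beta\big(4M^{2d+6-q}\big)^h\le\frac\sigma\beta\,2^{-h}\le\frac\sigma K\le\frac\sigma P.\qquad∎$$

**Proposition 9.** There is an absolute $C_1$ with the following property. Let $K\ge C_1$ and $(\log K)^{30}\le M\le K^{1/C_1}$. Suppose that:

- $[\xi,B]\ge1/K$ for all $\xi\in A$, and $|A||B|\ge nK^2/M$;
- $A\subset\Omega$ and $|\Omega|\le K^{4C_0}|A|$;
- some probability measure $\nu$ supported on a list $\mathcal T$ has $\|\hat\nu-\hat\mu_B\|_\infty\le1/(8K)$.

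Then some $\Gamma$ satisfies $|A\cap\Gamma|\ge|A|/2$, $|\Gamma|\le M^{O(1)}|A|$ and
$$\ell(\Gamma\mid\Omega,\mathcal T)\lesssim K^2\big(L+\log M\log(2|\Omega||\mathcal T|)\big).$$

*Proof.* Put $\sigma=|A|$ and $Q=M^{11(q+k)}$. We take $C_1$ large enough that Lemma 8 applies with $Q^4$ in place of $M$, and that every factor $M^{O(1)}$ below is at most $K$.

*Step 1: data paid for once.* Let $R$ range over the powers of two from $1$ to the first one exceeding $K^{4C_0}$. Choose $\Gamma_R$ as in Lemma 7 for the set $A$. We may take $\Gamma_1=\emptyset$ and take the last set to be $\Omega$. Every point of $A$ then lies in some $\Gamma_R\setminus\Gamma_{R/2}$.

Draw $O(K^2\log M)$ samples from $\nu$, so that the probability in (F4) with $\theta=1/(4K)$ is at most $Q^{-3}$. Let $\Sigma=\{|\hat{\tilde\nu}|\ge1/(2K)\}$. By (F1), at most $64M\sigma$ points have $|\hat\mu_B|\ge1/(8K)$. By Markov's inequality, some outcome satisfies
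$$|A\setminus\Sigma|\le\sigma/4,\qquad|\Sigma\cap\Gamma_R|\le R\sigma/Q^2+64M\sigma\quad\text{for all }R.\tag6$$
The sets $\Sigma$ and $\Gamma_R$ fit within the claimed cost. All costs below are conditional on them and on $\Omega$.

We now cover $A\cap\Sigma$ greedily. Let $X$ be the uncovered part, and suppose $|X|\ge\sigma/4$. By (F2), the set $Y=\{t\in B:[X,t]\ge1/(2K)\}$ has $|Y|\ge|B|/(16M)$.

*Step 2: a cheap container for part of $Y$.* We claim that some $\Gamma^*$ satisfies
$$|\Gamma^*|\le M^{O(1)}|B|,\qquad|Y\cap\Gamma^*|\ge M^{-O(1)}|B|,\qquad\ell(\Gamma^*)\lesssim K^2L/M.\tag7$$

Apply (F2) to $(Y,X)$ and pigeonhole over the $O(\log K)$ values of $R$. This gives $R$ and $X'\subset X\cap(\Gamma_R\setminus\Gamma_{R/2})$ such that $|X'|\ge\sigma/M^3$ and $[\xi,Y]\ge1/(4K)$ on $X'$. By monotonicity of even moments,
$$\mathbb E_t|\hat\mu_{X'}|^k\le2M^{3k}/(R|X'|).\tag8$$

To prove (7), it is enough to find $\Gamma'$ with
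$$|\Gamma'|\le Q^3\sigma,\qquad|X'\cap\Gamma'|\ge\sigma/Q,\qquad\ell(\Gamma')\lesssim K^2L/M.\tag9$$
Indeed, $(Y,X'\cap\Gamma')$ is then a $(4K,Q^4)$-rectangle, and Lemma 8(a) gives (7).

If $R\le Q^2$, then $\Gamma'=\Gamma_R$ satisfies (9). So assume $R>Q^2$. By (F2), the set $Y'=\{t\in Y:[X',t]\ge1/(8K)\}$ has $|Y'|\gtrsim|B|/M^6$. Hence $(X',Y'')$ is an $(8K,M^{11})$-rectangle whenever $Y''\subset Y'$ and $|Y''|\ge|Y'|/2$.

Apply Lemma 7 to $Y'$ with parameter $R/Q$. Call the resulting set $\Delta$. It costs $O(KL)$.

- Suppose $Y''=Y'\cap\Delta$ is at least half of $Y'$. Then $|\Delta|\lesssim(R/Q)|Y''|$. By (8) and the choice of $Q$, Lemma 8(b) applies to $(X',Y'')$ with container $\Delta$. It gives (9).
- Otherwise $Y''=Y'\setminus\Delta$ is at least half of $Y'$, and $\mathbb E_t|\hat\mu_{Y''}|^k\le2^kQ/(R|Y''|)$. By (6), $X'$ lies in the set $\Sigma\cap\Gamma_R$ of size at most $65M^4(R/Q^2)|X'|$. So Lemma 8(b) applies to $(Y'',X')$. It gives (7) directly.

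*Step 3: back to $X$.* Let $Y^*=Y\cap\Gamma^*$. Then $[X,Y^*]\ge1/(2K)$. By (F3), for some $T\le4K$ at least $\sigma T^{-3/2}/16$ points of $X$ have $[\xi,Y^*]\ge T/(4K)$.

If $T\le\sqrt M$, cover these points using Lemma 4. Including $\Gamma^*$, the cost is $O((K/T)^2(L+\log M\log2|\Omega|))$.

If $T>\sqrt M$, do not describe $\Gamma^*$. Instead apply Lemma 5 to $\mu_{Y^*}$ with $N=K^2$. It misses at most $M^{O(1)}\sigma/K^4\le\sigma/K^3$ points, so it covers at least half of those in question. Since $\sqrt T\ge\log^7K$, the cost is $O(K^2T^{-3/2}L)$.

In both cases we cover $\gtrsim\sigma T^{-3/2}$ new points with a set of size at most $M^{O(1)}\sigma/T^2$. The cost is $O(T^{-3/2}K^2(L+\log M\log2|\Omega|))$. Over all steps $\sum T^{-3/2}\lesssim1$, which proves the proposition. ∎

## 5. Describing a Fourier transform at all levels

Call $F:G\to\mathbb C$ *$(H,\eta)$-codable* if there are algebraic-valued functions $g_j$ ($j\in\mathbb Z$), finitely many of them nonzero, with
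$$\sum_{j:\,g_j\ne0}4^{-j}(\ell(g_j)+L)\le H,\qquad\sum_{j\in\mathbb Z}4^{-j}\,\mathbb P_t(|F-g_j|>2^{-j})\le\eta .$$
Put $\mathcal L(s)=L+\log(16s)\log\log(16s)$. In this section $s\ge1$ and $1/\epsilon$ are powers of two of size $(2n/\delta)^{O(1)}$, and $\epsilon$ is below a small absolute constant.

**Proposition 10.** If $|\Lambda|\le s$, then $\hat1_\Lambda/s$ is $(\epsilon^{-O(1)}\mathcal L(s),\,O(\epsilon/s))$-codable.

*Proof.* Write $F_X=\hat1_X/s$. Let $J$ be least with $4^J\ge s/\epsilon$. The levels are $j=0,\dots,J$.

*Stage 1: large containers.* Put $\Lambda_{-1}=\Lambda$. Obtain $\Omega_j$ by applying Proposition 6 to $\Lambda_{j-1}$ with $K=2^j/\epsilon$, and let $\Lambda_j=\Lambda_{j-1}\setminus\Omega_j$. We may take $\Lambda_J=\emptyset$.

The pieces $\Lambda_{i-1}\cap\Omega_i$ are disjoint. Hence the numbers $c_i=2^{-i/4}+|\Lambda_{i-1}\cap\Omega_i|/s$ have bounded sum, and $\sum_j4^{-j}\ell(\Omega_j)\lesssim\epsilon^{-2}L$.

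For $i\ge1$, the conclusion of Proposition 6 at level $i-1$ bounds the energy of the $i$th piece by $O(\epsilon^24^{-i}c_is^3)$. By the Minkowski and Hölder inequalities,
$$\mathbb E_t|F_{\Lambda_j}|^4\lesssim\frac{\epsilon^24^{-j}}s\sum_{i>j}2^{-(i-j)/2}c_i .$$
Markov's inequality now gives
$$\sum_j4^{-j}\,\mathbb P_t(|F_{\Lambda_j}|>2^{-j})\lesssim\epsilon^2/s.\tag{10}$$
Let $\Omega_j^*=\bigcup_{i\le j}\Omega_i$. Fix an integer $s_1=(s/\epsilon)^{O(1)}$ with $s_1\ge|\Omega_J^*|$ and $s_1\ge(s/\epsilon)^5$.

*A fixed list of points.* Let $\mathcal B$ be the family of sets $\{\operatorname{Re}\hat x>c\}$ with $c\in\mathbb R$ and $|\operatorname{supp}x|\le s_1$. For a fixed support these sets have VC dimension at most $2s_1+1$. So $|\mathcal B|\le n^{O(s_1)}$ by the Sauer–Shelah lemma. By Hoeffding's inequality, some list $\mathcal T$ of $O(s_1^3\log n)$ points satisfies
$$\big|\mathbb E_{t\in\mathcal T}1_B(t)\chi(t,\xi)-\mathbb E_t1_B(t)\chi(t,\xi)\big|\le1/s_1\qquad(B\in\mathcal B,\ \xi\in G).\tag{11}$$
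Take the first shortest such list. It can be computed from $s_1$, so it costs $O(L)$.

*Stage 2: small containers.* Put $w=\epsilon/(J+1)$, and let $M$ be the least power of two with $M\ge w^{-40}$. Then
$$\mathcal L':=L+\log M\log(2s_1|\mathcal T|)\le\epsilon^{-O(1)}\mathcal L(s).$$
Process the levels in increasing order. At level $j$, put $K=2^j$ and let $X$ be the part of $\Lambda\cap\Omega_j^*$ not yet covered in this stage.

If $K\le M^{C_1+1}$, cover $X$ by $\Omega_j^*$, which has size at most $M^{O(1)}s$.

Otherwise, repeat the following step while $\mathbb P_t(|F_X|>1/K)>wK^2/s$. Choose $\omega$ so that $B=\{\operatorname{Re}\omega F_X>1/(2K)\}$ has $|B|\ge wnK^2/(4s)$. By (F3), for some $T$ the set
$$A=\{\xi\in X:[\xi,B]\ge1/K'\},\qquad K'=4K/T,$$
has $|A|\ge sT^{-3/2}/4$. By (F1), $|A|\le64s/(wT^2)$, so $T\lesssim w^{-2}$. It follows that
$$K'\ge K/M\ge M^{C_1},\qquad|A||B|\ge nK'^2/M,\qquad|\Omega_j^*|\le K'^{4C_0}|A|.$$
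Let $\nu$ be uniform on the entries of $\mathcal T$ that lie in $B$. By (11), $\|\hat\nu-\hat\mu_B\|_\infty\le2n/(s_1|B|)\le1/(8K')$.

Proposition 9 therefore covers half of $A$ by a set, which we may take inside $\Omega_j^*$. Its size is at most $M^{O(1)}|A|$ and its cost is $O(K'^2\mathcal L')=O(K^2\mathcal L'|A|/s)$.

Let $\Gamma_j$ be the union of the containers chosen at level $j$, and let $X_j$ be the final $X$ at that level. Each element of $\Lambda$ is newly covered at most once. Hence
$$|\Gamma_j|\le M^{O(1)}s,\qquad\sum_j4^{-j}\ell(\Gamma_j\mid\Omega_j^*)\lesssim\mathcal L',\qquad\sum_j4^{-j}\,\mathbb P_t(|F_{X_j}|>2^{-j})\le\frac\epsilon s.\tag{12}$$

*Stage 3: values.* Let $Z_j=\Lambda\cap\bigcup_{i\le j}\Gamma_i$, so that $\Lambda=\Lambda_j\sqcup X_j\sqcup Z_j$. Apply Lemma 3 with
$$y_j=1_{Z_j\setminus Z_{j-1}}/s,\qquad\pi_j=\mu_{\Gamma_j}/(J+1),\qquad\theta_j=2^{-j},$$
where $\pi_j=0$ if $\Gamma_j$ is empty. Use the tests $\operatorname{Re}\omega\chi(t,\cdot)$ for $t\in\mathcal T$ and all $\omega$. Here $R=M^{O(1)}$, so $\sum4^{-j}T_j\lesssim\log M$.

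Each set $\{\operatorname{Re}\omega(F_{Z_j}-\hat p_j)>2^{-j}\}$ belongs to $\mathcal B$ and misses $\mathcal T$. By (11),
$$\mathbb P_t(|F_{Z_j}-\hat p_j|>2^{1-j})\le4/s_1.\tag{13}$$

Take $g_{j-2}=\hat p_j$ for $0\le j\le J$, and let all other $g_j$ be zero. The error is $O(\epsilon/s)$ by (10), (12), (13), together with $|F_\Lambda|\le1$ and $4^{-J}\le\epsilon/s$. Finally,
$$\ell(\hat p_j)\lesssim\sum_{i\le j}\big(L+\ell(\Omega_i)+\ell(\Gamma_i\mid\Omega_i^*)+T_i\log2|\mathcal T|\big).$$
Summing with weights $4^{-j}$ gives the cost bound. ∎

**Proposition 11.** If $\|x\|_1\le1$ and $\|x\|_2^2\le1/s$, then $\hat x$ is $(\epsilon^{-O(1)}\mathcal L(s),\,O(\epsilon/s))$-codable.

*Proof.* We use two rules. First, taking all $g_j=0$ shows that every $F$ is $(0,\frac43\mathbb E_t|F|^2)$-codable.

Second, suppose $F_l$ is $(H_l,\eta_l)$-codable by functions $g_j^{(l)}$. Let $a_l,b_l$ be powers of two with $\sum1/b_l\le1$. Then $\sum\omega_la_lF_l$ is
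$$\Big(O\Big(\sum(a_lb_l)^2H_l\Big),\ \sum(a_lb_l)^2\eta_l\Big)\text{-codable},$$
by the functions $g_j=\sum_l\omega_la_l\,g^{(l)}_{j+\log_2(a_lb_l)}$.

By the second rule we may assume $x\ge0$. Binary expansion gives
$$x=x'+\sum_{l\ge0}\frac{2^l\epsilon}s1_{\Lambda^{(l)}},\qquad0\le x'\le\min(x,\epsilon/s),\qquad|\Lambda^{(l)}|\le s_l:=\frac s{4^l\epsilon^2}.$$
Only the terms with $s_l\ge1$ occur. Since $\|x'\|_2^2\le\epsilon/s$, the first rule handles $x'$.

The transform of the $l$th term is $a_l\hat1_{\Lambda^{(l)}}/s_l$, where $a_l=2^{-l}/\epsilon$ and $a_l^2/s_l=1/s$. Choose $b_l\asymp(l+1)^2$, and apply Proposition 10 with accuracy $\epsilon/b_l^3$. The total error is $O(\epsilon/s)$. The total cost is at most $\sum_l4^{-l}(b_l/\epsilon)^{O(1)}\mathcal L(s)\le\epsilon^{-O(1)}\mathcal L(s)$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* We may assume that $s\le4n$, that $s$ and $1/\delta$ are powers of two, and that $\delta$ is small. It suffices to obtain the factor $1-O(\delta)$ for all $x$ with $\|x\|_1\le1$ and $\|x\|_2^2=1/s$.

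*Step 1: a minorant.* For each such $x$, fix functions $g_j$ from Proposition 11 with $\epsilon=\delta$. This choice does not depend on the sample. Let $J$ be least with $4^J\ge s/\delta$. For $0\le j\le J$ put $S_j=\{|g_j|\ge2^{1-j}\}$. On $S_j$, either $|\hat x|\ge2^{-j}$ or $|\hat x-g_j|>2^{-j}$. Hence
$$\sum_j4^{-j}\,\mathbb P_t(S_j)\lesssim1/s,\qquad\sum_j4^{-j}\ell(S_j)\le\delta^{-O(1)}\mathcal L(s).\tag{14}$$
Define
$$\varphi_j(z)=\min\{(|z|^2-4^{2-j})_+,\ 3\cdot4^{2-j}\},\qquad\psi_x=\sum_{j=0}^J1_{S_j}\,\varphi_j(\hat x).$$
For $|z|\le1$ we have $\sum_j\varphi_j(z)=(|z|^2-4^{2-J})_+$. If $\varphi_j(\hat x(t))>0$ and $t\notin S_j$, then $|\hat x(t)-g_j(t)|>2^{-j}$. Therefore
$$0\le\psi_x\le|\hat x|^2\le1,\qquad\mathbb E_t\psi_x\ge(1-O(\delta))/s.\tag{15}$$
It remains to bound $Z=\sup_x\sum_{i\le m}(\mathbb E_t\psi_x-\psi_x(t_i))$.

*Step 2: few samples fall in the sets $S_j$.* Let $N(S)=\#\{i:t_i\in S\}$, and write $N_j=N(S_j)$. We have $\mathbb E2^{N(S)}\le4^{m\mathbb P_t(S)}$. By Kraft's inequality, the variable
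$$Z_0=\max_S\big(N(S)-2m\,\mathbb P_t(S)-\ell(S)\big)$$
satisfies $\mathbb E(Z_0)_+\le\mathbb E2^{Z_0}\le1$. By (14) and the hypothesis on $m$, the variable $W=\sup_x\sum_j4^{-j}N_j$ has $\mathbb EW\lesssim m/s$.

*Step 3: descent inside the sets $S_j$.* Condition on the sample. Write $x/2=\sum_\omega\omega\,y_0(\cdot,\omega)$ with $y_0\ge0$ and $\|y_0\|_1\le1$. Apply Lemma 3 with $\pi_0$ uniform, $R=4n$, $y_j=\pi_j=0$ for $j\ge1$, and $\theta_j=\delta2^{-j}$. At level $j$ use the $4N_j$ tests
$$(\xi,\omega)\mapsto\operatorname{Re}\omega'\omega\chi(t_i,\xi),\qquad t_i\in S_j,\quad\omega'\in\{\pm1,\pm i\}.$$
The functions $f_j(t)=2\sum_{\xi,\omega}p_j(\xi,\omega)\,\omega\chi(t,\xi)$ then satisfy
$$|\hat x(t_i)-f_j(t_i)|\le3\delta2^{-j}\quad(t_i\in S_j),\qquad\sum_j4^{-j}T_j\lesssim\delta^{-2}L .$$
Since $\varphi_j$ is $2^{4-j}$-Lipschitz, replacing each $\varphi_j(\hat x)$ by $\varphi_j(f_j)$ changes the vector $(\psi_x(t_i))_i$ by $O(\delta W)$ in $\ell_1$ norm.

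A *record* $r$ of level $j$ consists of the sets $S_0,\dots,S_j$ and the multisets of tests used at levels $0,\dots,j$. It determines the vector
$$v(r)=\big(4^j1_{S_j}(t_i)\,\varphi_j(f_j(t_i))\big)_{i\le m},$$
and $\|v(r)\|_2^2\le48^2N_j$. Give the record the weight
$$c(r)=\sum_{l\le j}\big(\ell(S_l)+8\delta^2N_l+2T_l\log(1/\delta)\big).$$
Summing $\delta^{2T}$ over all multisets drawn from $4N$ tests, where $T$ is the size of the multiset, gives $(1-\delta^2)^{-4N}\le e^{8\delta^2N}$. With Kraft's inequality, $\sum_re^{-c(r)}\le1$ at each level.

Let $\varepsilon_i$ be independent random signs. Hoeffding's lemma and Jensen's inequality give, at each level,
$$\mathbb E_\varepsilon\sup_r\big(\delta\langle\varepsilon,v(r)\rangle-48^2\delta^2N_j-c(r)\big)\le0 .$$
Multiply by $4^{-j}/\delta$ and sum over $j$. Using (14) and $\sum_{j\ge l}4^{-j}\le2\cdot4^{-l}$, we obtain
$$\mathbb E_\varepsilon\sup_x\sum_i\varepsilon_i\psi_x(t_i)\lesssim\delta W+\delta^{-O(1)}\mathcal L(s).$$
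By symmetrization and Step 2, $\mathbb EZ\lesssim\delta m/s$, provided $C$ is large enough.

*Step 4: concentration.* Each $\psi_x$ takes values in $[0,1]$ and has variance at most $1/s$. Bousquet's inequality [4] gives
$$\mathbb P(Z\ge\mathbb EZ+\lambda)\le\exp\Big(-\frac{\lambda^2}{2m/s+4\,\mathbb EZ+2\lambda/3}\Big).$$
Take $\lambda=\delta m/s$ and combine with (15). ∎

*Proof of Corollary 2.* Apply Theorem 1 with $16s$ in place of $s$ and with $\delta=1/2$. Every vector $v$, inside or outside the cone, then satisfies
$$\|v\|_2\le\frac{\|v\|_1}{4\sqrt s}+\sqrt2\,\|\Phi v\|_2 .$$
Let $v=x^\sharp-x$. The inequality $\|x^\sharp\|_1\le\|x\|_1$ gives $\|v\|_1\le2\sqrt s\|v\|_2+2\sigma_s(x)$. Also $\|\Phi v\|_2\le2\eta$. Substituting gives $\|v\|_2\le\sigma_s(x)/\sqrt s+4\sqrt2\,\eta$. ∎
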